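\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Closed groups and pseudogroups of diffeomorphisms]{Hilbert's 5th
problem for closed groups and pseudogroups of diffeomorphisms}
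\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

The structure theory of Riemannian foliations depends on the fact that
the closure of the holonomy pseudogroup is a Lie pseudogroup. This
closure has a sheaf of vector fields, the Molino sheaf, whose flows
account for all of its elements near the identity
\cite[Appendix~D]{molino}. Working on a problem of E.~Ghys,
J.~A.~\'Alvarez L\'opez and A.~Candel \cite{AC} recovered this
infinitesimal structure from topological hypotheses when the leaves are
dense; see also \cite{AM}. In their argument, equicontinuity and
quasi-analyticity turn the closure into a locally compact local group.
Local connectedness and finite dimension then allow the solution of
Hilbert's 5th problem to be applied.

Without equicontinuity, the closure of a holonomy pseudogroup is often
infinite dimensional, and the theory of locally compact groups gives no
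information on it. One is led to the version of the 5th problem for
infinite groups, which Hilbert also proposed \cite{hilbert}: if a group
of transformations depends continuously on its parameters, possibly
infinitely many, is it generated by infinitesimal transformations? This
paper gives an affirmative answer for all closed groups of $C^\infty$
diffeomorphisms of closed manifolds, and for all closed pseudogroups of
$C^\infty$ local diffeomorphisms. No invariant geometric structure is
assumed.

Let $\Diff(M)$ be the group of $C^\infty$ diffeomorphisms of a closed
manifold $M$, with the $C^\infty$ topology. The \emph{Lie algebra} of a
closed subgroup $H$ is the space $\fh$ of vector fields whose flows are
contained in $H$. The path components of the open subsets of $H$ form a
base of a finer group topology, and the resulting group is denoted by
$H^a$.

\begin{thmA}
Let $H$ be a closed subgroup of $\Diff(M)$.
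\begin{enumerate}
\item $H$ is a topological manifold modelled on $\fh$ if and only if it
is locally connected. The group $H^a$ is always such a manifold.
\item If $g$ is joined to the identity by a continuous path in $H$, then
it is joined to the identity by a smooth isotopy in $H$, and it is a
limit of products of flows of $\fh$. In particular, if $H$ contains an
arc, then it contains a non-trivial flow.
\end{enumerate}
\end{thmA}

The local version provides every smooth foliation with a Molino sheaf
that has a topological description. The definitions are given in
Section~\ref{s:pseudo}.

\begin{thmB}
Let $\HH$ be a closed pseudogroup of local diffeomorphisms of a manifold
$T$, and let $\fg$ be the sheaf of vector fields whose local flows belong
to $\HH$. Let $h_t:U\to T$, $0\le t\le1$, be a continuous path in $\HH$
with $h_0=\id_U$, and let $x\in U$. Then, around $x$, the map $h_1$ is the
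end of a smooth isotopy in $\HH$ that starts at the identity and whose
velocity fields are sections of $\fg$. The points $h_1(x)$ obtained in
this way form the leaf through $x$ of the singular foliation spanned by
$\fg$.
\end{thmB}

Both theorems come from a factorization
$g=\exp X_0\,\exp X_1\,\exp X_2\cdots$, where the vector fields $X_j$
depend continuously on $g$. The main step is to extract approximate roots
inside the group. Diffeomorphisms at distance $s$ from the identity
compose additively, up to an error of about $s^2$. If a high derivative
is under control, then, up to the same error, they lie in a vector space
whose dimension is a very small power of $1/s$. A fixed point argument in
that space replaces an arbitrarily wild path by an almost straight one,
using words of polynomial length in the dimension. These words are short
enough for the construction to be iterated.

For finite dimensional Lie groups, the corresponding statements are
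Cartan's closed subgroup theorem and H.~Yamabe's theorem on arcwise
connected subgroups \cite{yamabe}. The use of Brouwer's theorem on
products of paths is Yamabe's idea (see also \cite{goto}), and the
rapidly convergent iteration is in the style of Nash and Moser
\cite{hamilton}. S.~Bochner and D.~Montgomery \cite{BM} treated locally
compact groups of diffeomorphisms, and A.~Gleason and R.~Palais \cite{GP}
treated finite dimensional arcwise connected groups. The closest infinite
dimensional result is linear: W.~Banaszczyk's work \cite{banaszczyk} shows
that closed connected additive subgroups of nuclear spaces are vector
subspaces. The general subgroup problem is discussed by K.-H.~Neeb
\cite[(FP5)]{neeb} and in \cite{GN}. Manifold structures on particular
groups of diffeomorphisms have been obtained from the geometric structure
that they preserve, as in \cite{EM,smilde}. Flows in closures of
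pseudogroups were found under dynamical hypotheses by I.~Nakai
\cite{nakai}, and by F.~Loray and J.~Rebelo \cite{LR}. J.~Giblin and
V.~Markovic \cite{GM} classified the closed transitive groups of circle
homeomorphisms that contain a non-constant path.

Two limitations should be noted. The individual transformations are
assumed to be smooth, so these theorems do not include that of \cite{AC},
where the transverse smooth structure has to be constructed. Also, the
charts given by Theorem~A are only topological. On the other hand,
Theorem~A is false in every finite differentiability class, as shown in
the last section.

\section{Diffeomorphisms close to the identity}

Fix an embedding $M\subset\R^N$, a tubular retraction $\pi$ onto $M$, and
a smooth function $0\le\kappa\le1$ that equals $1$ on $M$ and has compact
support in the tube. For smooth $u:M\to\R^N$, let
$Eu=\kappa\cdot(u\circ\pi)$, and let $\|u\|_k$ be the $C^k$ norm of $Eu$
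on $\R^N$. This applies to the space $\fX(M)$ of vector fields. For
$g,h\in\Diff(M)$, write
$$
u_g=g-\id\;,\qquad \|g\|_k=\|u_g\|_k\;,\qquad d(g,h)=\sup|g-h|\;.
$$
The time one map of $X\in\fX(M)$ is denoted by $\exp X$. The constants
$C$ and $C_k$ are at least $1$, depend only on the above choices and on
$k$, and may change from line to line.

The norms satisfy the usual interpolation inequality
\begin{equation}\label{e:interp}
\|u\|_l\le C_k\,\|u\|_0^{1-l/k}\,\|u\|_k^{l/k}\qquad(0\le l\le k)\;.
\end{equation}
Truncating the Fourier series of $Eu$ on a large cube gives, for each
$R\ge1$, a continuous linear operator $p_R$ on $C^\infty(M,\R^N)$ with
\begin{equation}\label{e:rank}
\operatorname{rank}p_R\le CR^N\;,\qquad
\|u-p_Ru\|_0\le C_kR^{N-k}\|u\|_k\quad(k>N)\;.
\end{equation}

A \emph{word} of length $m$, with \emph{letters} $g_i$, is an expression
$w=g_1^{e_1}\cdots g_m^{e_m}$ with $e_i=\pm1$. Its \emph{$k$-weight} is
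$\omega_k=\sum_i\|g_i\|_k$. Clearly $\|w\|_0\le\omega_0$. It is essential
that the following estimates are independent of $m$.

\begin{lemma}\label{l:words}
There is some $0<\epsilon_0<1$ such that every word with
$\omega_1\le\epsilon_0$ has the following properties.
\begin{enumerate}
\item[(a)] $\|w\|_k\le C_k\omega_k$ for all $k$.
\item[(b)] $\|u_w-\sum_ie_iu_{g_i}\|_0\le C\omega_0\omega_1$.
\item[(c)] $w$ is $2$-Lipschitz for the distance of $\R^N$. If $w$ is
divided into consecutive subwords $w_1,\dots,w_n$, then, for arbitrary
$h_i\in\Diff(M)$,
$$
d(w,h_1\cdots h_n)\le2\sum_id(w_i,h_i)\;.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Each $g_i$ extends to the diffeomorphism $\id+Eu_{g_i}$ of $\R^N$, so it
is enough to work there. Let $|f|_k$ denote the $C^k$ norm of $f-\id$. If
$|f|_1,|h|_1\le1/2$, then the chain rule and interpolation give the
standard estimates
$$
|fh|_k\le|f|_k+|h|_k+C_k\big(|f|_k|h|_1+|f|_1|h|_k\big)\;,\qquad
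|f^{-1}|_k\le C_k|f|_k\;.
$$
Let $f_j$ be the product of the first $j$ factors of $w$. For
$\epsilon_0$ small, the case $k=1$ and induction give
$|f_j|_1\le C\omega_1\le1/2$. Hence
$$
|f_{j+1}|_k\le(1+C_k\|g_{j+1}\|_1)\,|f_j|_k+C_k\|g_{j+1}\|_k\;,
$$
which yields (a). Next, $w(x)-x=\sum_ie_i\,Eu_{g_i}(x_i)$ for certain
points with $|x_i-x|\le\omega_0$, which yields (b). Finally, every $f_j$
is $2$-Lipschitz, and (c) follows by replacing $w_i$ with $h_i$ one at a
time, starting from the right.
\end{proof}

\begin{lemma}\label{l:euler}
Let $r_i\in\Diff(M)$ and let $m_i\to\infty$ be integers. Suppose that
$m_iu_{r_i}\to X$ in the $C^\infty$ topology, with
$\|X\|_1\le\epsilon_0/2$. Then $X\in\fX(M)$, and
$r_i^{\lfloor tm_i\rfloor}\to\exp tX$ in $\Diff(M)$ for $0\le t\le1$.
Moreover $\|\exp X\|_k\le C_k\|X\|_k$ for every vector field with
$\|X\|_1\le\epsilon_0/2$.
\end{lemma}

\begin{proof}
The map $X$ is tangent to $M$, being a limit of rescaled chords. We have
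$m_i\,d(r_i,\exp(X/m_i))\to0$, so Lemma~\ref{l:words}(c) gives uniform
convergence. By Lemma~\ref{l:words}(a), the powers are bounded in every
norm, and thus they converge in the $C^\infty$ topology. For the last
assertion, take $r_i=\exp(X/i)$ and pass to the limit in
Lemma~\ref{l:words}(a).
\end{proof}

Consequently, if $H$ is a closed subgroup, $r_i\in H$ and
$i\,u_{r_i}\to X$, then $X\in\fh$: take $m_i=\lfloor\epsilon i\rfloor$
with $\epsilon$ small. Thus the closed set $\fh$ is a vector space, and
it contains the velocity fields of all smooth isotopies in $H$. Being
invariant by $H$, it is also closed under brackets.

For a closed subspace $\fh\subset\fX(M)$, let $\ell^1(\fh)$ be the
Fr\'echet space of sequences $X=(X_j)_{j\ge0}$ in $\fh$ such that
$\sum_j\|X_j\|_k<\infty$ for all $k$.

\begin{lemma}\label{l:product}
The limit $\Phi(X)=\lim_n\exp X_0\cdots\exp X_n$ defines a continuous map
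$\Phi:\ell^1(\fX(M))\to\Diff(M)$. For each $X$, the isotopy $\Phi(tX)$,
$0\le t\le1$, is smooth on $[0,1]\times M$.
\end{lemma}

\begin{proof}
If $a$ is large, the previous lemmas give
$$
\|\exp X_a\cdots\exp X_b\|_k\le C_k\sum_{j\ge a}\|X_j\|_k
$$
for all $b\ge a$. As $b\to\infty$, these products form a uniform Cauchy
sequence, bounded in every norm. So they converge in the $C^\infty$
topology to a map that is $C^1$ close to the identity, and hence is a
diffeomorphism. The same estimate gives the continuity of $\Phi$, because
the terms of a convergent sequence in $\ell^1(\fX(M))$ have uniformly
small tails.

Consider $[0,1]$ as an arc of a circle $S^1$, and extend the function $t$
to some $\phi\in C^\infty(S^1)$. The last assertion follows by applying
the first one to the vector fields $\phi X_j$ on $S^1\times M$.
\end{proof}

One fact on orbits will also be needed. Let $\DD$ be a distribution of
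variable rank, spanned by smooth local vector fields whose flows preserve
$\DD$. By the theorem of Stefan and Sussmann \cite{stefan,sussmann}, the
orbits of those vector fields are the leaves of a singular foliation
tangent to $\DD$.

\begin{lemma}\label{l:leaf}
A smooth curve tangent to $\DD$, along which $\DD$ has constant rank $p$,
is contained in a leaf.
\end{lemma}

\begin{proof}
Around any point of the curve there is a chart in which $\DD$ contains
the first $p$ coordinate fields \cite{stefan}. These span $\DD$ along the
curve, so the other coordinates are locally constant on it.
\end{proof}

\section{Closed groups of diffeomorphisms}

Bounds for the derivatives of a path will be treated as parameters. Let
$\cA$ be the space of sequences $A=(A_k)_{k\ge1}$ in $[1,\infty)$, with
the product topology. Recall that a locally bounded real function on a
metrizable space is dominated by a continuous one.

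\begin{defn}
Let $\delta>0$ and $K\in\N$. A non-empty set $Y\subset\Diff(M)\times\cA$
is called \emph{$(\delta,K)$-admissible} if:
\begin{itemize}
\item every non-empty slice $\{g\mid(g,A)\in Y\}$ is path connected and
contains $\id$; and
\item $\|g\|_0\le\delta$, $\|g\|_K\le1$ and $\|g\|_k\le A_k$ for all
$(g,A)\in Y$ and $k\ge1$.
\end{itemize}
\end{defn}

\begin{theorem}\label{t:factor}
There are $\delta>0$ and $K\in\N$ such that, for every
$(\delta,K)$-admissible set $Y$, there is a continuous map
$X:Y\to\ell^1(\fX(M))$ with $\Phi(X(g,A))=g$. If $Y\subset H\times\cA$
for a closed subgroup $H$, then $X$ takes values in $\ell^1(\fh)$.
\end{theorem}

Sections~\ref{s:roots} and~\ref{s:proof} contain the proof. Its
consequences for groups are derived first.

Let $H$ be a closed subgroup of $\Diff(M)$. The group $H^a$ is
metrizable, and a continuous map from a locally path connected space to
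$H$ is also continuous as a map to $H^a$ \cite{GP}. In particular
$\Phi:\ell^1(\fh)\to H^a$ is continuous. Let $H_0$ be the path component
of the identity, with the topology of $H^a$, and let $\mathcal P$ be the
Polish group of paths in $H$ starting at $\id$. The end point map
$\mathcal P\to H_0$ is a continuous open surjective homomorphism, since
it sends the paths contained in an open neighborhood of $\id$ onto the
path component of $\id$ in that neighborhood. Hence $H_0$ is a Polish
group.

\begin{cor}\label{c:section}
Let $V$ be the path component of $\id$ in the set of those $g\in H$ with
$\|g\|_0<\delta$ and $\|g\|_K<1$, considered as an open subset of $H^a$.
Then there is a continuous map $\sigma:V\to\ell^1(\fh)$ with
$\Phi\circ\sigma=\id_V$.
\end{cor}

\begin{proof}
The paths satisfying the two inequalities form an open subset
$\mathcal O\subset\mathcal P$, which is completely metrizable, and the
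end point map $\mathcal O\to V$ is a continuous open surjection. A
theorem of Michael \cite{michael} states that a continuous open map from
a complete metric space onto a paracompact space admits an upper
semicontinuous choice of non-empty compact subsets of its fibers. Let
$g\mapsto\psi(g)$ be such a choice. The function
$$
g\mapsto\max\{\|\gamma(t)\|_k\mid\gamma\in\psi(g),\ 0\le t\le1\}
$$
is locally bounded on $V$, so it is dominated by a continuous function
$A_k(g)\ge1$.

Let $Y$ be the set of pairs $(g,A)$ such that $g$ is the end of some
$\gamma\in\mathcal O$ with $\|\gamma(t)\|_k\le A_k$ for all $k$ and $t$.
This set is admissible and contains $(g,A(g))$ for all $g\in V$. Define
$\sigma(g)=X(g,A(g))$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
The connected group $H_0$ is generated by $V$. So (2) follows from
Corollary~\ref{c:section} and Lemma~\ref{l:product}.

By Corollary~\ref{c:section}, $V$ is homeomorphic to a retract of the
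open subset $\Phi^{-1}(V)$ of a Fr\'echet space. It is therefore an
absolute neighborhood retract (ANR), and so is $H_0$, because this is a
local property of metrizable spaces \cite{BP}. According to Dobrowolski
and Toru\'nczyk \cite{DT}, a Polish group that is an ANR is either a
finite dimensional Lie group or a manifold modelled on the Hilbert space
$\ell^2$.

Suppose that $\dim\fh=\infty$. If $H_0$ were a finite dimensional Lie
group, its action on $M$ would be smooth \cite[Chapter~V]{mz}. Every flow
of $\fh$ is a one parameter subgroup of $H_0$, so $\fh$ would have finite
dimension. Thus $H_0$ is modelled on $\ell^2$. By the theorem of Anderson
and Kadec \cite{BP}, $\ell^2$ is homeomorphic to every infinite
dimensional separable Fr\'echet space, and in particular to $\fh$.

Suppose that $\dim\fh<\infty$. Then $\fh$ is the algebra of an effective
action of a connected Lie group $G$ \cite{palais}, and there is a
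continuous injective homomorphism $G\to H_0$. The products defining
$\Phi$ converge in $G$, and their limit is continuous on $\ell^1(\fh)$.
So $\sigma$ provides a continuous inverse on $V$, and $H_0\cong G$.

This shows that $H^a$ is modelled on $\fh$. Finally, a locally connected
Polish space is locally path connected, so $H=H^a$ when $H$ is locally
connected. The converse implication in (1) is clear.
\end{proof}

\begin{cor}\label{c:orbits}
The orbits of $H_0$ are the leaves of the singular foliation spanned by
$\fh$.
\end{cor}

\begin{proof}
The distribution spanned by $\fh$ is invariant by $H$. Hence
Lemma~\ref{l:leaf} applies to the trajectories of the smooth isotopies
given by Theorem~A. The reverse inclusion is obvious.
\end{proof}

\begin{example}
The centralizer in $\Diff(M)$ of any set of homeomorphisms is closed. If
it contains an arc, then those homeomorphisms commute with a non-trivial
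smooth flow. No arithmetic or hyperbolicity condition is involved.
\end{example}

\begin{example}
The automorphism group of a closed Poisson manifold need not be locally
path connected \cite{marcut}. By Theorem~A, this is the only obstruction
for it to be a topological manifold modelled on the Poisson vector
fields.
\end{example}

\begin{example}
Let $H$ be the automorphism group of a smooth foliation $\FF$ of $M$ with
dense leaves. Then $\FF$ is a Lie foliation just when its infinitesimal
automorphisms span $TM$ \cite[Chapter~4]{molino}. By
Corollary~\ref{c:orbits}, this happens if and only if any point can be
moved to any other by a continuous path in $H$ starting at the identity.
\end{example}

\section{Approximate roots}\label{s:roots}

Let $S$ be a path connected subset of $\Diff(M)$ containing $\id$. Let
$p:S\to V$ be a continuous map to a normed space, such that $p(\id)=0$
and $p(S)$ spans $V$. A \emph{continuous word} on a space $Z$ is an
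expression
$$
W(z)=c_1(z)^{e_1}\cdots c_\ell(z)^{e_\ell}\;,
$$
where the signs $e_i$ are fixed and the maps $c_i:Z\to S$ are continuous.
Its \emph{sum} is $\Sigma W(z)=\sum_ie_i\,p(c_i(z))$. The bounds in the
next lemma do not depend on any modulus of continuity of the paths in
$S$.

\begin{lemma}\label{l:straight}
Suppose that $\dim V\le D$ and $|p|\le s$ on $S$. For every integer
$q\ge1$, there is a continuous word $W$ on $V$, of length at most $80qD^3$
and with letters in a compact subset of $S$, such that $W(0)=\id$ and
$$
|\Sigma W(v)-v|\le8Ds/q\qquad\text{for all } v\in[0,1]\cdot p(S)\;.
$$
\end{lemma}

\begin{proof}
It may be assumed that $\dim V=D\ge1$. Choose $h_1,\dots,h_D\in S$ so that
the vectors $v_i=p(h_i)$ have a determinant whose absolute value is more
than half of the supremum over all such choices. Use them as a basis of
$V$. By Cramer's rule, the coordinates of all points of $p(S)$ are in
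$[-2,2]$.

Paths on $[0,1]$ will be extended to $\R$ by constants. Take a path
$\gamma_i$ in $S$ from $\id$ to $h_i$. On the cube $Q=[0,6D+4]^D$, define
$$
U(x)=\prod_{i=1}^D\ \prod_{j=0}^{6D+3}\gamma_i(x_i-j)\;.
$$
The sum of the $i$th block is
$\lfloor x_i\rfloor v_i+p(\gamma_i(x_i-\lfloor x_i\rfloor))$. So every
coordinate of $\Sigma U(x)-x$ is bounded by $3D$ in absolute value.

Let $z$ be the center of $Q$, and let $b$ be one of the vectors
$\pm v_i/q$. For $0\le t\le1$, the map
$x\mapsto x-\Sigma U(x)+z+tb$ sends $Q$ into itself. By Browder's
parametric form of Brouwer's theorem \cite{browder}, the fixed points of
these maps contain a connected subset of $[0,1]\times Q$ that meets both
$\{0\}\times Q$ and $\{1\}\times Q$. Hence the open subset of
$[0,1]\times Q$ defined by
$$
|\Sigma U(x)-z-tb|<s/q^2
$$
contains a path $(t(\tau),x(\tau))$ with $t(0)=0$ and $t(1)=1$. Put
$$
U_b(\tau)=U(x(0))^{-1}\,U(x(\tau))\;.
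$$
This continuous word on $\R$ has length at most $20D^2$. For $\tau\le0$,
it equals $\id$ and its sum is zero. For $\tau\ge1$, its sum is within
$2s/q^2$ of $b$. For every $\tau$, its sum has norm at most $3s/q$.

For $v=\sum_ia_iv_i$, define
$$
W(v)=\prod_{i=1}^D\ \prod_{j=0}^{2q-1}
U_{v_i/q}(qa_i-j)\;U_{-v_i/q}(-qa_i-j)\;.
$$
Its length is at most $80qD^3$, its letters lie on the paths $\gamma_i$,
and $W(0)=\id$. Suppose that $|a_i|\le2$. In the $i$th block,
$\lfloor q|a_i|\rfloor$ factors have argument at least $1$, at most one
has argument in $(0,1)$, and the others have non-positive argument. So
the sum of this block differs from $a_iv_i$ by at most
$2q\cdot2s/q^2+3s/q+s/q=8s/q$.
\end{proof}

The constants of the iteration are now fixed, with no attempt at economy.
Let $\theta=1/200$ and $L=4000$, and take an integer
$$
K\ge N+2N(L+3)/\theta\;.
$$
In particular $(L+1)/K\le\theta/2$. Given a large integer $a_0$, put
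$$
a_{n+1}=a_n+\lfloor a_n/10\rfloor\;,\qquad s_n=2^{-a_n}\;,\qquad
\delta=s_0/2\;.
$$
Each $s_n/s_{n+1}$ is an integer, and
\begin{equation}\label{e:scales}
s_n^{1.1}\le s_{n+1}\le s_n^{1.09}\;,\qquad
s_n^{18}\le s_{n+30}\le s_{n+29}\le s_n^{12}\;,\qquad
2^n\le s_n^{-\theta}\;.
\end{equation}
The integer $a_0$ is chosen last. It is so large that, for the finitely
many exponents $c>0$ used below, $\sum_{i\ge n}s_i^c\le2s_n^c$, and
$s_0^{-c}$ absorbs the constants depending only on $M$ and $K$. It does
not depend on the admissible set $Y$, which is fixed from now on.

\begin{defn}
A \emph{family} is a continuous map $f:Y\to\Diff(M)$ with
$f(\id,A)=\id$, together with continuous functions
$B_k(f):\cA\to[1,\infty)$, $k\ge1$, such that
$\|f(g,A)\|_k\le B_k(f)(A)$. It is of \emph{level $n$} if
$\|f\|_0\le s_n$ and $\|f\|_K\le s_n^{-L}$ at all points of $Y$.
\end{defn}

By \eqref{e:interp}, a family of level $n$ satisfies
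\begin{equation}\label{e:C1}
\|f\|_1\le s_n^{1-\theta}\;.
\end{equation}

\begin{prop}\label{p:root}
Let $f$ be a family of level $n$, and let $s=s_n$ and $m=s_n/s_{n+1}$.
There is a family $r$ with the following properties.
\begin{enumerate}
\item Every value of $r$ is a word of length at most $s^{-1/2}$ whose
letters are values of $f$.
\item $\|u_r-u_f/m\|_0\le s^{5/4}$ on $Y$.
\item $\sup_Y\|r\|_K\le C_Ks^{-1/2}\sup_Y\|f\|_K$.
\item $B_k(r)=C_ks^{-1/2}B_k(f)$ for $1\le k\le n$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $R=s^{-\theta/(2N)}$ in \eqref{e:rank}, and put $p(c)=p_Ru_c$. The
rank of $p_R$ is at most $D=\lfloor s^{-\theta}\rfloor$. By the choice of
$K$, every value $c$ of $f$ satisfies
\begin{equation}\label{e:trunc}
\|u_c-p(c)\|_0\le s^2\;,\qquad\|p(c)\|_0\le2s\;.
\end{equation}

The parameters are divided according to the size of the first $n$ bounds.
For each $n$-tuple $\beta$ of non-negative integers, let
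$$
\phi_\beta(A)=\prod_{k=1}^n
\max\big\{0,\,1-|\log_2B_k(f)(A)-\beta_k|\big\}\;.
$$
These functions form a locally finite partition of unity on $\cA$, and at
most $2^n$ of them are non-zero at each point. (For $n=0$, there is only
the function $1$.) Let $S_\beta$ consist of $\id$ and the values $f(g,A)$
with $\phi_\beta(A)>0$. This set is path connected, by admissibility.
Moreover
\begin{equation}\label{e:class}
\|c\|_k\le4B_k(f)(A)\qquad
\text{if $c\in S_\beta$, $\phi_\beta(A)>0$ and $1\le k\le n$}\;.
\end{equation}

Apply Lemma~\ref{l:straight} to $S_\beta$ and the span of $p(S_\beta)$,
with the norm $\|\cdot\|_0$ and $q=\lceil s^{-1/3}\rceil$. Let $W_\beta$
be the resulting word. Fix an order of the indices, and define
$$
r(g,A)=\prod_\beta W_\beta\big(\phi_\beta(A)\,p(f(g,A))/m\big)\;.
$$
The factors with $\phi_\beta(A)=0$ equal $\id$ and can be omitted. So $r$
is continuous, and $r(\id,A)=\id$. The remaining factors form a word of
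length
$$
\ell\le2^n\cdot80qD^3\le s^{-1/3-5\theta}\;,
$$
which gives (1). Its weights satisfy $\omega_0\le\ell s$ and
$\omega_1\le\ell s^{1-\theta}\le\epsilon_0$. By Lemma~\ref{l:words}(b),
\eqref{e:trunc} and Lemma~\ref{l:straight},
$$
\|u_r-u_f/m\|_0\le C\ell^2s^{2-\theta}+(\ell+1)s^2+2^n\cdot16Ds/q
\le Cs^{4/3-11\theta}\le s^{5/4}\;.
$$
Lemma~\ref{l:words}(a) gives (3) and, together with \eqref{e:class},
justifies the choice (4). For $k>n$, the norm $\|r(g,A)\|_k$ is dominated
by a locally bounded function of $A$, because the letters of each
$W_\beta$ lie in a compact set. Any continuous majorant with values in
$[1,\infty)$ serves as $B_k(r)$.
\end{proof}

\section{Infinite products of flows}\label{s:proof}

Theorem~\ref{t:factor} is proved in this section by two interlaced
iterations. The first one takes successive roots of a family, and
converges to a vector field. The second one corrects the error by adding
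a new factor. The correction is computed from a finite stage of the first
iteration rather than from its limit, and this avoids any loss of
derivatives.

Families $f_j$, $j\ge0$, will be constructed so that
\begin{equation}\label{e:hyp}
f_j\text{ is of level }j\quad\text{and}\quad\|f_j\|_0\le s_j/2\;.
\end{equation}
The first one is $f_0(g,A)=g$, with $B_k(f_0)(A)=A_k$. Given $f_j$, put
$r_{j,j}=f_j$. For $i\ge j$, let $r_{j,i+1}$ be obtained from $r_{j,i}$
by Proposition~\ref{p:root} at level $i$. Write
$$
m_{j,i}=s_j/s_i\;,\qquad X_{j,i}=m_{j,i}\,u_{r_{j,i}}\;,\qquad
P_{j,i}=r_{j,i}^{\,m_{j,i}}\;.
$$

\begin{lemma}\label{l:inner}
Suppose that $f_j$ satisfies \eqref{e:hyp}. Then $r_{j,i}$ is defined and
of level $i$ for every $i\ge j$. Moreover, for $i'\ge i\ge j$,
\begin{gather}
\|X_{j,i+1}-X_{j,i}\|_0\le s_js_i^{3/20}\;,\label{e:step}\\
\|X_{j,i}\|_0\le s_j\;,\qquad
\|X_{j,i}\|_1\le2s_j^{1-\theta}\;,\label{e:size}\\
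d(P_{j,i'},P_{j,i})\le s_js_i^{1/8}\;.\label{e:powers}
\end{gather}
\end{lemma}

\begin{proof}
Suppose that the construction has reached a family $r_{j,i}$ of level
$i$. By Proposition~\ref{p:root}(2), the left side of \eqref{e:step} is
at most $s_js_i^{5/4}/s_{i+1}\le s_js_i^{3/20}$. Adding these
inequalities gives $\|X_{j,i+1}\|_0\le s_j$; that is,
$\|r_{j,i+1}\|_0\le s_{i+1}$. Also
$$
\|r_{j,i+1}\|_K\le C_Ks_i^{-L-1/2}\le s_{i+1}^{-L}\;.
$$
So $r_{j,i+1}$ is of level $i+1$, and the construction continues.

It follows that $\|X_{j,i+1}-X_{j,i}\|_K\le2s_js_{i+1}^{-L-1}$.
Interpolation with \eqref{e:step} gives
$\|X_{j,i+1}-X_{j,i}\|_1\le s_js_i^{1/10}$. Together with \eqref{e:C1}
for $f_j$, this completes the proof of \eqref{e:size}.

Let $m=s_i/s_{i+1}$. By \eqref{e:size}, the word $r_{j,i+1}^m$ has weights
$\omega_0\le s_i$ and $\omega_1\le2s_i^{1-\theta}$. Thus
Lemma~\ref{l:words}(b) gives
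$$
d(r_{j,i+1}^m,r_{j,i})\le ms_i^{5/4}+Cs_i^{2-\theta}\le2s_i^{23/20}\;.
$$
Applying Lemma~\ref{l:words}(c) to the word $P_{j,i}$, whose $1$-weight is
$\|X_{j,i}\|_1$, we get $d(P_{j,i+1},P_{j,i})\le4s_js_i^{3/20}$. Summation
gives \eqref{e:powers}.
\end{proof}

Once $f_0,\dots,f_n$ have been constructed, define
$$
\Pi_n=P_{0,n+30}\,P_{1,n+30}\cdots P_{n,n+30}\;,\qquad
f_{n+1}=\Pi_n^{-1}f_0\;.
$$
This map is continuous on $Y$, and its value at the points $(\id,A)$ is
$\id$. As a word in $f_0$ and the $r_{j,n+30}$, its $1$-weight is at most
$\epsilon_0$, by \eqref{e:C1} and \eqref{e:size}. Therefore
\begin{equation}\label{e:high}
\|f_{n+1}\|_k\le
C_k\Big(\|f_0\|_k+\sum_{j\le n}m_{j,n+30}\,\|r_{j,n+30}\|_k\Big)\;.
\end{equation}
Define $B_k(f_{n+1})$ by the right side of \eqref{e:high}, with every norm
replaced by the corresponding bound $B_k$. Then $f_{n+1}$ is a family.

\begin{lemma}\label{l:outer}
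The family $f_{n+1}$ satisfies \eqref{e:hyp}.
\end{lemma}

\begin{proof}
Since $P_{n,n}=f_n$, the definition of $f_n$ means that
$$
f_0=P_{0,n+29}\cdots P_{n-1,n+29}\,P_{n,n}\;.
$$
Compare this product with $\Pi_n$. By Lemma~\ref{l:words}(c),
\eqref{e:powers} and \eqref{e:scales},
$$
d(\Pi_n,f_0)\le2\sum_{j<n}s_js_{n+29}^{1/8}+2s_n^{9/8}\le4s_n^{9/8}\;.
$$
The map $\Pi_n^{-1}$ is $2$-Lipschitz, so
$\|f_{n+1}\|_0\le8s_n^{9/8}\le s_{n+1}/2$.

For $j\le n$, the family $r_{j,n}$ is of level $n$. Each of the $30$ steps
from $r_{j,n}$ to $r_{j,n+30}$ multiplies the supremum of the norm
$\|\cdot\|_K$ by at most $C_Ks_n^{-9}$. Also
$\sum_{j\le n}m_{j,n+30}\le s_n^{-18}$. So \eqref{e:high} gives
$$
\|f_{n+1}\|_K\le C_Ks_n^{-288-L}\le s_{n+1}^{-L}\;,
$$
because $0.09\,L=360$.
\end{proof}

All of the families are now defined. Their norms of every order turn out
to grow with the same exponent $L$.

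\begin{lemma}\label{l:tame}
For each $k\ge1$, there is a continuous function $D_k:\cA\to[1,\infty)$
such that $\|r_{j,n}(g,A)\|_k\le D_k(A)\,s_n^{-L}$ whenever $j\le n$.
\end{lemma}

\begin{proof}
Let $b_n$ be the maximum of $B_k(f_0)$ and the functions $B_k(r_{j,n})$,
$j\le n$. For $n\ge k$, Proposition~\ref{p:root}(4) applies at all levels
from $n$ on. So the count in the previous proof gives
$b_{n+1}\le C_ks_n^{-288}b_n$, and hence
$$
b_{n+1}s_{n+1}^L\le C_ks_n^{72}\cdot b_ns_n^L\qquad(n\ge k)\;.
$$
Only finitely many of the factors $C_ks_n^{72}$ exceed $1$. Thus a
constant multiple of $\max_{n\le k}b_n$ can be taken as $D_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:factor}]
Fix $l\ge1$ and let $k=lK$. By Lemma~\ref{l:tame},
$$
\|X_{j,j}\|_k\le D_ks_j^{-L}\;,\qquad
\|X_{j,i+1}-X_{j,i}\|_k\le2D_ks_js_{i+1}^{-L-1}\;.
$$
Interpolation with \eqref{e:hyp} and \eqref{e:step} gives
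$$
\|X_{j,j}\|_l\le C_kD_ks_j^{1-\theta}\;,\qquad
\|X_{j,i+1}-X_{j,i}\|_l\le C_kD_ks_js_i^{1/10}\;.
$$
So $X_j=\lim_iX_{j,i}$ exists in the $C^\infty$ topology, locally
uniformly on $Y$, and $\|X_j\|_l\le C_kD_ks_j^{1-\theta}$. By
\eqref{e:size} and Lemma~\ref{l:euler}, each $X_j$ is a vector field and
\begin{equation}\label{e:flow}
\exp tX_j=\lim_i\,r_{j,i}^{\lfloor tm_{j,i}\rfloor}\qquad(0\le t\le1)\;.
\end{equation}
These bounds show that $X=(X_j)$ is a continuous map
$Y\to\ell^1(\fX(M))$.

By \eqref{e:powers} and \eqref{e:flow},
$d(\exp X_j,P_{j,n+30})\le s_js_{n+30}^{1/8}$ for $j\le n$. Then
Lemma~\ref{l:words}(c) gives $d(\Pi_n,\exp X_0\cdots\exp X_n)\to0$. The
proof of Lemma~\ref{l:outer} shows that $d(\Pi_n,f_0)\to0$. Therefore
$\Phi(X(g,A))=g$.

If $Y\subset H\times\cA$, then all of the families take values in $H$, by
Proposition~\ref{p:root}(1). If $H$ is closed, \eqref{e:flow} shows that
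$X_j\in\fh$.
\end{proof}

\section{Closed pseudogroups and Molino sheaves}\label{s:pseudo}

Let $\HH$ be a pseudogroup of $C^\infty$ diffeomorphisms between open
subsets of a manifold $T$. It is called \emph{closed} if it contains every
open embedding $U\to T$ that is a limit, in the weak $C^\infty$ topology,
of maps $U\to T$ of $\HH$. A \emph{continuous path} in $\HH$ is a path of
maps of $\HH$ with a common domain, continuous for that topology. Every
pseudogroup of local diffeomorphisms has a \emph{closure}, which is the
smallest closed pseudogroup containing it.

Assume that $\HH$ is closed. The local vector fields whose local flows
belong to $\HH$ form a sheaf $\fg$. It is invariant by $\HH$, and closed
under $C^\infty$ limits and multiplication by constants.

To apply the previous sections, let $q=\dim T$, and fix a closed
hypersurface $M\subset\R^{q+1}$ that meets the open ball of radius $3$
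about the origin in a flat disk through the origin. Let
$B_\rho=\{x\in M\mid|x|<\rho\}$. Fix a cut-off function $\chi$ supported
in $B_{5/2}$ and equal to $1$ on $B_2$. Given a point of $T$, use a chart
centered at it to identify $B_3$ with an open subset of $T$. For
$\rho\le2$, put
$$
H_\rho=\{g\in\Diff(M)\mid g(B_\rho)\subset B_3,\ g|_{B_\rho}\in\HH\}\;.
$$
These sets have three evident properties.
\begin{itemize}
\item[(i)] If $h\in\HH$ is $C^1$ close to the identity on
$\overline{B_{5/2}}$, then $\id+\chi\cdot(h-\id)$ defines an element of
$H_2$.
\item[(ii)] A word with letters in $H_\rho$ and $0$-weight at most
$a<\rho$ belongs to $H_{\rho-a}$. Indeed, the successive images of a point
of $B_{\rho-a}$ remain in $B_\rho$.
\item[(iii)] If $g\in\Diff(M)$ is a limit of elements of $H_\rho$ and
$\|g\|_0\le1$, then $g\in H_\rho$.
\end{itemize}

\begin{lemma}\label{l:sheaf}
The sheaf $\fg$ is a sheaf of Lie algebras, and it contains the velocity
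fields of all smooth isotopies in $\HH$.
\end{lemma}

\begin{proof}
Suppose that $h_i\in\HH$ and $i(h_i-\id)\to X$ in a chart. Apply
Lemma~\ref{l:euler} to $\id+\chi\cdot(h_i-\id)$, with
$m_i=\lfloor\epsilon i\rfloor$ and $\epsilon$ small. By (i)--(iii),
$\exp(t\epsilon\chi X)\in H_1$ for $0\le t\le1$. So $X$ is a section of
$\fg$ on $B_1$. This proves the assertion on velocity fields and, by
composing two flows, that $\fg$ is closed under sums. A bracket is a limit
of difference quotients of push-forwards by a flow, so $\fg$ is also
closed under brackets.
\end{proof}

\begin{lemma}\label{l:domains}
If $Y\subset H_2\times\cA$ in Theorem~\ref{t:factor}, then
$\Phi(tX(y))\in H_1$ for all $y\in Y$ and $0\le t\le1$.
\end{lemma}

\begin{proof}
Put $\rho_0=2$ and $\rho_{j+1}=\rho_j-4s_j^{1/2}$. Then $\rho_j\ge3/2$ for
all $j$. It will be shown by induction that $f_j$ takes values in
$H_{\rho_j}$. This is true for $j=0$.

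Suppose that it is true for some $j$. By Proposition~\ref{p:root}(1), the
step from $r_{j,i}$ to $r_{j,i+1}$ uses words of $0$-weight at most
$s_i^{1/2}$. So, by (ii), every $r_{j,i}$ takes values in
$H_{\rho_j-2s_j^{1/2}}$. Then \eqref{e:size} gives
\begin{equation}\label{e:domain}
r_{j,i}^{\,m}\in H_{\rho_j-3s_j^{1/2}}\qquad(|m|\le m_{j,i})\;.
\end{equation}

Now suppose that the assertion holds for all $j\le n$. Define $g_0=f_0$,
and $g_{j+1}=P_{j,n+30}^{-1}\,g_j$ for $j\le n$, so that
$g_{n+1}=f_{n+1}$. Since
$g_j=P_{j,n+30}\cdots P_{n,n+30}\,f_{n+1}$, we have
$\|g_j\|_0\le2s_j$. Thus $g_{j+1}$ is a word in two letters, of $0$-weight
at most $3s_j\le s_j^{1/2}$. By (ii) and \eqref{e:domain},
$g_j\in H_{\rho_j}$ implies $g_{j+1}\in H_{\rho_{j+1}}$. Hence
$f_{n+1}\in H_{\rho_{n+1}}$, and the induction is complete.

By \eqref{e:flow}, \eqref{e:domain} and (iii), $\exp tX_j\in H_{3/2}$ for
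$0\le t\le1$. Since $\sum_j\|\exp tX_j\|_0\le\sum_js_j\le1/2$, the result
follows from (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem~B]
Write $\tau\sim t$ if, around $h_\tau(x)$, the map $h_th_\tau^{-1}$ is the
end of a smooth isotopy in $\HH$ that starts at the identity. This is an
equivalence relation on $[0,1]$, because isotopies can be reversed and,
after a change of parameter, concatenated.

Fix $\tau$, and take a small chart centered at $h_\tau(x)$. For $t$ in a
small compact interval that is a neighborhood of $\tau$ in $[0,1]$, the
maps
$$
g_t=\id+\chi\cdot(h_th_\tau^{-1}-\id)
$$
form a path in $H_2$ through $\id$, with $\|g_t\|_0\le\delta$ and
$\|g_t\|_K\le1$. By compactness, there is some $A\in\cA$ with
$\|g_t\|_k\le A_k$ for all $k$ and all such $t$. The pairs $(g_t,A)$ form
an admissible set. By Lemmas~\ref{l:domains} and~\ref{l:product},
$\tau\sim t$ for all of these $t$. So the equivalence classes are open,
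and $0\sim1$.

The velocity fields of the resulting isotopy belong to $\fg$ by
Lemma~\ref{l:sheaf}. The distribution spanned by $\fg$ is invariant by
$\HH$, so Lemma~\ref{l:leaf} shows that $h_1(x)$ is in the leaf of $x$.
Conversely, every point of that leaf is reached from $x$ by following
finitely many local flows of $\fg$.
\end{proof}

For an arbitrary smooth foliation $\FF$, let $\HH$ be the closure of its
holonomy pseudogroup, and call $\fg$ the \emph{Molino sheaf} of $\FF$. For
Riemannian foliations of closed manifolds this is the usual notion, and
its orbits give the leaf closures \cite[Appendix~D]{molino}.

\begin{cor}
Let $\FF$ be a smooth foliation with dense leaves. Then its Molino sheaf
and $T\FF$ span a regular foliation $\FF'$ that contains $\FF$. One has
$\FF'=\FF$ if and only if every continuous path in $\HH$ is constant. The
foliation $\FF'$ has only one leaf if and only if the continuous paths in
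$\HH$ that start at the identity act transitively on each component of the
transversal.
\end{cor}

\begin{proof}
The set where the distribution spanned by $\fg$ has maximal rank is open,
non-empty and invariant by holonomy. So it is the whole transversal. The
remaining assertions follow from Theorem~B, applied to $h_th_0^{-1}$ in
the case of a path $h_t$ that does not start at the identity.
\end{proof}

\section{On the hypotheses}

The examples of this section are groups of shears
$(x,y)\mapsto(x,y+\varphi(x))$ of the torus $\R^2/\Z^2$, where
$\varphi:\R/\Z\to\R$ and $\varphi(0)=0$. In every differentiability class,
the additive group of these functions is embedded in this way as a closed
group of transformations.

The first two examples use a group that goes back to K.~H.~Hofmann; see
\cite{neeb}. Let $\Lambda\subset L^1[0,1]$ be the closed subgroup of
integer valued functions. Multiplication by the characteristic function of
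$[0,t]$ contracts $\Lambda$, as well as each of its balls about zero.
However, no non-zero element of $\Lambda$ is divisible by all positive
integers. So $\Lambda$ has no non-trivial one parameter subgroup.

\begin{example}
Let $0\le r<\infty$. By the theorem of Banach and Mazur, $L^1[0,1]$ is
isomorphic to a closed subspace of $C[0,1]$. Integrating $r$ times and
extending from an arc to the circle, it becomes a closed subspace of the
$C^r$ functions with $\varphi(0)=0$. So $\Lambda$ is a closed,
contractible and locally contractible group of $C^r$ diffeomorphisms of
the torus that contains no non-trivial flow. Hence both parts of Theorem~A
fail in class $C^r$.
\end{example}

\begin{example}
The formula
$$
\varphi(x)=\sum_{n\ge1}e^{-n}\sin(2\pi nx)\int_0^1t^nf(t)\,dt
$$
defines a continuous linear injection of $L^1[0,1]$ into the $C^\infty$
functions. The image of $\Lambda$ is a path connected group of $C^\infty$
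diffeomorphisms with no non-trivial flow. So closedness cannot be omitted
from Theorem~A, although it is not needed in Yamabe's theorem.
\end{example}

\begin{example}
The smooth functions of the form $\sum_{n\ge1}k_ne^{-n}\sin(2\pi nx)$,
with $k_n\in\Z$, define a closed subgroup $H$ of $C^\infty$
diffeomorphisms. It is totally disconnected but not discrete. Here
$\fh=0$, the group $H^a$ is discrete, and $H$ is not a manifold. So local
connectedness is not automatic, in contrast with the case of closed
subgroups of finite dimensional Lie groups.
\end{example}

\begin{thebibliography}{99}

\bibitem{AC} J. A. \'Alvarez L\'opez and A. Candel, {\em Topological
description of Riemannian foliations with dense leaves}, Pacific J. Math.
{\bf 248} (2010), 257--276; arXiv:1311.3491.

\bibitem{AM} J. A. \'Alvarez L\'opez and M. F. Moreira Galicia, {\em
Topological Molino's theory}, Pacific J. Math. {\bf 280} (2016), 257--314.

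\bibitem{banaszczyk} W. Banaszczyk, {\em Additive Subgroups of Topological
Vector Spaces}, Lecture Notes in Math. {\bf 1466}, Springer, Berlin, 1991.

\bibitem{BP} C. Bessaga and A. Pe\l czy\'nski, {\em Selected Topics in
Infinite-Dimensional Topology}, PWN, Warsaw, 1975.

\bibitem{BM} S. Bochner and D. Montgomery, {\em Locally compact groups of
differentiable transformations}, Ann. of Math. {\bf 47} (1946), 639--653.

\bibitem{browder} F. E. Browder, {\em On continuity of fixed points under
deformations of continuous mappings}, Summa Brasil. Math. {\bf 4} (1960),
183--191.

\bibitem{DT} T. Dobrowolski and H. Toru\'nczyk, {\em Separable complete
ANR's admitting a group structure are Hilbert manifolds}, Topology Appl.
{\bf 12} (1981), 229--235.

\bibitem{EM} D. G. Ebin and J. Marsden, {\em Groups of diffeomorphisms and
the motion of an incompressible fluid}, Ann. of Math. {\bf 92} (1970),
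102--163.

\bibitem{GM} J. Giblin and V. Markovic, {\em Classification of continuously
transitive circle groups}, Geom. Topol. {\bf 10} (2006), 1319--1346.

\bibitem{GP} A. M. Gleason and R. S. Palais, {\em On a class of
transformation groups}, Amer. J. Math. {\bf 79} (1957), 631--648.

\bibitem{GN} H. Gl\"ockner and K.-H. Neeb, {\em Infinite-Dimensional Lie
Groups}, arXiv:2602.12362.

\bibitem{goto} M. Goto, {\em On an arcwise connected subgroup of a Lie
group}, Proc. Amer. Math. Soc. {\bf 20} (1969), 157--162.

\bibitem{hamilton} R. S. Hamilton, {\em The inverse function theorem of
Nash and Moser}, Bull. Amer. Math. Soc. {\bf 7} (1982), 65--222.

\bibitem{hilbert} D. Hilbert, {\em Mathematical problems}, Bull. Amer.
Math. Soc. {\bf 8} (1902), 437--479.

\bibitem{LR} F. Loray and J. C. Rebelo, {\em Minimal, rigid foliations by
curves on $\mathbb{CP}^n$}, J. Eur. Math. Soc. {\bf 5} (2003), 147--201.

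\bibitem{marcut} I. M\u{a}rcu\c{t}, {\em Poisson structures whose Poisson
diffeomorphism group is not locally path-connected}, arXiv:2001.00644.

\bibitem{michael} E. Michael, {\em A theorem on semi-continuous set-valued
functions}, Duke Math. J. {\bf 26} (1959), 647--651.

\bibitem{molino} P. Molino, {\em Riemannian Foliations} (with appendices by
G. Cairns, Y. Carri\`ere, E. Ghys, E. Salem and V. Sergiescu), Progress in
Mathematics {\bf 73}, Birkh\"auser, Boston, 1988.

\bibitem{mz} D. Montgomery and L. Zippin, {\em Topological Transformation
Groups}, Interscience, New York, 1955.

\bibitem{nakai} I. Nakai, {\em Separatrices for non solvable dynamics on
$\mathbb{C},0$}, Ann. Inst. Fourier {\bf 44} (1994), 569--599.

\bibitem{neeb} K.-H. Neeb, {\em Towards a Lie theory of locally convex
groups}, Japan. J. Math. {\bf 1} (2006), 291--468; arXiv:1501.06269.

\bibitem{palais} R. S. Palais, {\em A global formulation of the Lie theory
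of transformation groups}, Mem. Amer. Math. Soc. {\bf 22} (1957).

\bibitem{smilde} W. Smilde, {\em Lie groups of Poisson diffeomorphisms},
arXiv:2108.11490.

\bibitem{stefan} P. Stefan, {\em Accessible sets, orbits, and foliations
with singularities}, Proc. London Math. Soc. {\bf 29} (1974), 699--713.

\bibitem{sussmann} H. J. Sussmann, {\em Orbits of families of vector fields
and integrability of distributions}, Trans. Amer. Math. Soc. {\bf 180}
(1973), 171--188.

\bibitem{yamabe} H. Yamabe, {\em On an arcwise connected subgroup of a Lie
group}, Osaka Math. J. {\bf 2} (1950), 13--14.

\end{thebibliography}
\end{document}
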